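# Infinitely many projectively unique 4-polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many projectively unique 4-polytopes. This disproves the McMullen–Shephard conjecture that there are only eleven, and it settles the finiteness question of Perles and Shephard in all remaining dimensions. We prove more for every $d\ge4$: projectively unique $d$-polytopes are dense among convex bodies, and every algebraic $(d-1)$-polytope is a facet of one.

## 1. Introduction

A polytope is *projectively unique* if every isomorphism of its face lattice with that of another polytope is induced by a projective transformation. It is *algebraic* if its vertices have algebraic coordinates.

**Previous results.** For $d\le3$ there are only finitely many types of projectively unique $d$-polytopes [G, §4.8]. Perles and Shephard [PS] asked whether this holds in every dimension. Shephard listed eleven projectively unique 4-polytopes, each with at most nine facets. The McMullen–Shephard conjecture says that this list is complete ([M]; see [AZ]).

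Adiprasito and Ziegler [AZ] constructed infinitely many projectively unique $d$-polytopes for each $d\ge69$. They obtained such families over any real number field, in a dimension depending on the field. In dimension 4 they found infinitely many polytopes with realization spaces of dimension at most 96, whereas projective uniqueness requires at most 24. To my knowledge, the question remained open for $4\le d\le68$, and no twelfth example was known for $d=4$.

Adiprasito and Padrol [AP] proved that every algebraic polytope is a face of a projectively unique polytope, with no uniform bound on the codimension. Below [B] and Dobbins [D] showed that the projective type of an algebraic face can be forced in codimension two, but without projective uniqueness of the ambient polytope.

**New results.**

**Theorem A.**

1. For every multiple $n\ge1000$ of 4, there is an explicit rational projectively unique 4-polytope $Q_n$ with $12n-10$ facets.
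2. There are at least $M^{(1-o(1))M}$ combinatorial types of projectively unique 4-polytopes with at most $M$ facets.
3. For every number field $\mathbb F\subset\mathbb R$, there are infinitely many types of projectively unique 4-polytopes that are realizable over a field $\mathbb K\subseteq\mathbb R$ exactly when $\mathbb F\subseteq\mathbb K$.

For comparison, the total number of types of 4-polytopes with at most $M$ facets is $M^{O(M)}$ [A].

**Theorem B.** For $d\ge4$, every convex body in $\mathbb R^d$ is a Hausdorff limit of projectively unique $d$-polytopes. In particular, there are infinitely many types of projectively unique $d$-polytopes if and only if $d\ge4$.

**Theorem C.** For $d\ge4$, every algebraic $(d-1)$-polytope is a facet of a projectively unique $d$-polytope.

Theorem C is sharp. It fails for $d=3$. Moreover, every face of a projectively unique polytope is projectively equivalent to an algebraic one, since every polytope has an algebraic realization.

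Theorem C also settles the last case of another conjecture of Shephard, which was disproved in dimension 5 and left open in dimension 4 in [AP]. A *subpolytope* is the convex hull of a subset of the vertices.

**Corollary D.** Some combinatorial type of 4-polytope cannot be realized as a subpolytope of a stacked 4-polytope.

**The idea.** A product of two $n$-gons has $n^2$ vertices but only $O(n)$ degrees of freedom. A small truncation through five or more vertices adds four parameters and imposes at least five equations. There is room for quadratically many disjoint truncations, and linearly many suffice to remove all freedom. For Theorems B and C, we bend facets of a given polytope into parabolic cylinders and make the same truncations where two cylinders meet.

Encoding arithmetic by incidences goes back to von Staudt, and encoding it in polygonal faces of 4-polytopes to Richter-Gebert [R]. Sections 2–4 contain the complete proof of Theorem A(1).

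## 2. Matching faces

Let $V$ be the space of affine functions on $\mathbb R^d$. For a face $G$ of a $d$-polytope $Q$, let $G^\perp\subseteq V$ consist of the functions vanishing on $G$. Thus $\dim G^\perp=\operatorname{codim}G$.

Throughout, $Q'\subset\mathbb R^d$ is an arbitrary polytope with a face lattice isomorphism $G\mapsto G'$ from $Q$. A map $\varphi\in GL(V)$ *matches* $G$ if $\varphi(G^\perp)=(G')^\perp$. If $\varphi$ matches faces $G_k$, then it also matches:

- **(M1)** any face $G$ with $G^\perp=\sum G_k^\perp$;
- **(M2)** any face $G$ with $G^\perp=\bigcap G_k^\perp$, that is, any face affinely spanned by the $G_k$.

In both cases the face lattice gives one inclusion, and the dimensions agree.

**Lemma 1.** If for every $Q'$ some $\varphi$ matches all facets, then $Q$ is projectively unique.

*Proof.* By (M1), $\varphi$ matches every vertex $v$. Hence $(\varphi u)(v')=\mu_vu(v)$ for all $u\in V$, with $\mu_v\ne0$. Let $g_F\ge0$ and $g'_F\ge0$ be corresponding facet inequalities, and write $\varphi g_F=\nu_Fg_F'$. Taking absolute values gives
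$$|\nu_F|\,g_F'(v')=|\mu_v|\,g_F(v).$$
The maps $(g_F)_F$ and $(|\nu_F|g'_F)_F$ therefore embed the cones over $Q$ and $Q'$ linearly onto the same cone, sending corresponding vertices to the same ray. ∎

## 3. Strips and tests

### Definitions

A *chart* is a pair $C=(m,\ell)$ in $V$ such that $U_C=\langle1,m,\ell\rangle$ has dimension 3. For a polynomial $q=c_0+c_1X+c_2X^2$, put $q_C=c_0+c_1m+c_2\ell$. For $s\in\mathbb R$, put
$$L_s=\{q_C:q(s)=0\},\qquad R_s=Q\cap\{m=s,\ \ell=s^2\}.$$
The *chord inequality* of $a,b$ is $((X-a)(X-b))_C\ge0$.

A *strip* $(C,S)$ of $Q$ consists of a chart and a finite set $S\subset\mathbb R$ of at least four *nodes*, such that:

- $R_s$ is a ridge (a face of codimension two) for each $s\in S$;
- the chord inequality of any two consecutive nodes defines a facet.

The ridges $R_s$ are pairwise disjoint, and $R_s^\perp=L_s$. Each of these chord facets contains exactly two of them. Write $L'_s=(R'_s)^\perp$.

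Fix two strips $(C,S)$ and $(D,T)$ with $\dim(U_C+U_D)=5$. Write $\tilde R_t,\tilde L_t,\tilde L'_t$ for the objects of the second strip. Everything below also applies with the strips exchanged.

A *block* consists of six consecutive nodes $t_0<\dots<t_5$ of $T$ with equal spacing $\delta$. Its polynomial is
$$\beta=\frac{(X-t_0)(X-t_1)}{2\delta^2}.$$
Thus $\beta\ge0$ on $T$, and $\beta$ takes the values $0,0,3,6$ at $t_0,t_1,t_3,t_4$.

A *test* is a quadratic $\alpha$ with positive leading coefficient, together with at least three *marked* nodes of $S$. Its values at marked nodes must lie in $\{0,-3,-6\}$, and the value $0$ must occur. Its *span* is the interval $\{\alpha\le0\}$.

A test and a block determine the *cut*
$$h=\alpha_C+\beta_D\ge0.$$
A *witness* is a pair $(s,t)$ with $s$ marked, $t\in\{t_0,t_1,t_3,t_4\}$ and $\alpha(s)+\beta(t)=0$. We say that $Q$ *carries* the test on the block if $h\ge0$ on $Q$ and the following holds: for every witness $(s,t)$, there is a point of $R_s\cap\tilde R_t$ near which $Q$ is defined by $h\ge0$ and the four facet inequalities at $R_s$ and $\tilde R_t$.

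In that case $h$ defines a facet. Indeed, at a witness with $t=t_3$ or $t_4$, it becomes negative along the chord towards the preceding node, so it is not redundant.

At a witness $(s,t_k)$, let $B$ be the chord facet of $t_k,t_{k+1}$. Moving along this chord does not decrease $h$. So the faces $R_s\supset R_s\cap B\supset R_s\cap\tilde R_{t_k}$ have codimensions $2,3,4$. The same holds in $Q'$, whence
$$(R'_s\cap B')^\perp=L'_s\oplus(B')^\perp,\qquad (R'_s\cap\tilde R'_{t_k})^\perp=L'_s\oplus\tilde L'_{t_k}.\tag{1}$$

**How these conditions will be checked.** Our polytopes will be given by inequalities. For each witness $(s,t)$ we will find a feasible point with chart coordinates $(s,s^2,t,t^2)$ at which exactly five inequalities are tight: the cut, the two chords at $t$, and two independent inequalities from $L_s$. Increasing the fourth coordinate slightly makes the first three strict. Hence $Q$ is full-dimensional, $R_s$ is a ridge, and the last two inequalities define facets. Every node will be marked in some test. This one check therefore shows both that we have strips and that the tests are carried.

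### What tests force

For consecutive nodes $a<b<c$, the *planarity test* has $\alpha(a)=\alpha(c)=0$ and $\alpha(b)=-6$, with these three nodes marked. For the rest of this section, assume that **each planarity test of each strip is carried on three different blocks of the other strip**.

**Lemma 2.** The space $U'=\sum_{s\in S}L'_s$ has dimension 3. In the projective plane $\mathbb P(U'^*)$, the points annihilating the $L'_s$ are distinct vertices of a convex polygon, in the order of $S$. The same holds for $W'=\sum_{t\in T}\tilde L'_t$.

*Proof.* Let $a<b<c$ be consecutive nodes, and suppose $L'_a\cap L'_c=0$. Consider one of the three blocks for their planarity test. Let $B$ be its chord facet of $t_0,t_1$. The facet $H$ of the cut differs from $B$ and contains both $R_a\cap B$ and $R_c\cap B$. If $h',g'$ define $H',B'$, then (1) gives
$$h'=u_a+\lambda g'=u_c+\mu g',\qquad u_a\in L'_a,\quad u_c\in L'_c.$$
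If $\lambda=\mu$, then $u_a=u_c=0$ and $H'=B'$, which is false. Hence $g'\in L'_a+L'_c$.

The three blocks thus give three functions whose restrictions to $R'_a$ lie in a space of dimension at most 2. These restrictions define three distinct facets of $R'_a$. This is impossible: a linear dependence would make one a nonnegative combination of the others, so one facet would lie in another.

Thus $L'_a\cap L'_c\ne0$. The space $L'_c$ also contains the function defining the facet through $R'_b$ and $R'_c$, which lies in $L'_b\setminus L'_a$. So $L'_c\subseteq L'_a+L'_b$. The latter space has dimension 3, and induction gives $\dim U'=3$.

Evaluation maps the cone over $Q'$ onto a cone in $U'^*$. This cone is pointed, because $U'$ is spanned by facet functions. Each $R'_s$ spans a ray of it, exposed by the sum of the two facet functions at $R'_s$. These rays are distinct, and consecutive ones lie in a common proper face. ∎

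**Lemma 3.** The space $U'\cap W'$ is spanned by a nonzero function $o$ lying in no $L'_s$ and no $\tilde L'_t$. Let $x_s$ be the point annihilating $L'_s$ in the affine plane
$$\Pi=\{x\in U'^*:x(o)=1\}.$$
For each block there are nonzero numbers $c_3,c_4$ with the following property. For every test $\alpha$ carried on that block, some affine function on $\Pi$ takes the value $0$, $c_3$ or $c_4$ at each marked $x_s$, according as $\alpha(s)=0$, $-3$ or $-6$.

*Proof.* Each node $s$ belongs to a witness $(s,t)$. If $L'_s\cap W'\ne0$, then $L'_s+W'$ has dimension at most 4. By (1), all of $W'$ then vanishes on $R'_s\cap\tilde R'_t$. This contradicts the disjointness of the ridges of the second strip. Hence $L'_s\cap W'=0$, and likewise $\tilde L'_t\cap U'=0$. In particular, $\dim(U'\cap W')\le1$.

Let $h'$ define the facet of $Q'$ corresponding to a cut. By (1), $h'\in L'_s+\tilde L'_t$ for all its witnesses. Write $h'=\alpha'+\beta'$ with $\alpha'\in U'$ and $\beta'\in W'$. If $U'\cap W'=0$, this decomposition is unique. Then $\alpha'$ lies in three of the $L'_s$, and $\beta'$ in three of the $\tilde L'_t$. Lemma 2 gives $\alpha'=\beta'=0$, a contradiction. So $o$ exists.

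Define $y_t\in W'^*$ in the same way as $x_s$. The functionals $x_s$ and $y_t$ agree on $o$. They therefore extend to a functional on $U'+W'$ annihilating $L'_s+\tilde L'_t$. For every witness this gives
$$x_s(\alpha')+y_t(\beta')=0.$$
A marked zero of $\alpha$ gives $y_{t_0}(\beta')=y_{t_1}(\beta')$. After moving a multiple of $o$ from $\beta'$ to $\alpha'$, we have $\beta'=\lambda g'$, where $g'$ defines the chord facet of $t_0,t_1$ in $Q'$. If $\lambda=0$, then $\alpha'$ vanishes at three non-collinear points, and $h'=0$. So we may scale to $\lambda=1$. Now take the function $\alpha'$ and the numbers $c_k=-y_{t_k}(g')$. ∎

We use two consequences.

- **Parallel tests.** Suppose two marked nodes $a,b$ have value $0$, and two others $a^*,b^*$ have a common nonzero value. Then $x_ax_b\parallel x_{a^*}x_{b^*}$. Such a test exists whenever $a<a^*<b^*<b$ and $a+b=a^*+b^*$.
- **Ratio tests.** Suppose marked nodes $a,b,c,e$ have values $-6,-6,-3,0$. Let $\lambda\ne0$ be an affine function vanishing at $x_a,x_b$. The *ratio* $\lambda(x_e)/\lambda(x_c)$ equals $c_4/(c_4-c_3)$, so it depends only on the block.

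**Lemma 4.** Suppose $S$ contains an arithmetic progression, identified with $0,\dots,n$ by an affine change of $X$, where $n\ge22$. Put $Y=X-k$. Suppose $Q$ carries the following tests, the last two on a common block.

| Test | Marked values of $Y$ | Values of $k$ |
|---|---|---|
| $3Y(Y-3)$ | $0,1,2,3$ | $0,\dots,n-3$ |
| $Y(Y-4)$ | $0,1,3,4$ | $0,\dots,n-4$ |
| $Y(Y-1)/2-6$ | $0,1,3,4$ | $3$ |
| $Y(Y-2)/8-6$ | $0,2,6,8$ | $14$ |

Then $\Pi$ has affine coordinates in which $x_s=(s,s^2)$ throughout the progression.

*Proof.* Put $e_k=x_{k+1}-x_k$. Consecutive $e_k$ are independent by Lemma 2. The first row gives $e_k+e_{k+2}=\rho_ke_{k+1}$ for some numbers $\rho_k$. By the second row,
$$e_k+e_{k+3}=(\rho_k-1)e_{k+1}+(\rho_{k+1}-1)e_{k+2}$$
is a multiple of $e_{k+1}+e_{k+2}$. So all $\rho_k$ equal one number $\rho$.

The affine function with values $0,0,1$ at $x_k,x_{k+1},x_{k+2}$ has values $1+\rho\ne0$ and $\rho+\rho^2$ at $x_{k+3},x_{k+4}$. The third test therefore has ratio $\rho$. The differences of the even-indexed points satisfy the same recurrence with coefficient $\rho^2-2$, so the fourth test has ratio $\rho^2-2$.

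Thus $\rho^2-2=\rho$ and $\rho\ne-1$, which gives $\rho=2$. The second differences of the $x_k$ are constant. Hence $x_k=x_0+ku+k^2v$ with $u,v$ independent. ∎

Call any node $s$ *standard* if $x_s=(s,s^2)$ in these coordinates. The two coordinate functions are elements of $U'$. Sending $m,\ell$ to them, and $1$ to $o$, defines an isomorphism
$$\varphi_C:U_C\to U',\qquad \varphi_C(1)=o,\qquad \varphi_C(L_s)=L'_s\ \text{ for all standard }s.\tag{2}$$

**Lemma 5.** If $\varphi$ matches $R_s$ and $\tilde R_t$ for all witnesses of a carried test, then it matches the facet of its cut.

*Proof.* By (M1), it matches the faces $R_s\cap\tilde R_t$. A function vanishing on all of them has the form $q_C+r_D$, with $q(s)+r(t)=0$ at all witnesses. Then $r(t_0)=r(t_1)$. After moving a constant to $q$, we have $r=\lambda\beta$. Now $q-\lambda\alpha$ has three zeros, so the function is $\lambda h$. Apply (M2). ∎

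Finally, suppose $\alpha\ge-K$ at all nodes. If nodes $s,t$ satisfy $\alpha(s)+\beta(t)\le0$, then $(s,t)$ lies in the *box*
$$\{\alpha\le0\}\times\{\beta\le K\}.$$
So cuts with disjoint boxes are strict at each other's witnesses.

## 4. The explicit family

**Proof of Theorem A(1).** Let $A=\operatorname{conv}\{(s,s^2):s=0,\dots,n\}$. The two factors of $A\times A\subset\mathbb R^4$ give charts $C,D$, each with nodes $0,\dots,n$.

For each factor, take three copies of every planarity test $6Y(Y-2)$, where $Y=X-k$ and $0\le k\le n-2$. Take also the tests of Lemma 4. This makes $5n-6$ tests per factor.

Give the three planarity tests types $r=0,1,2$, and the first two rows of the table types $r=3,4$. Such a test has *colour* $\kappa=5(k\bmod5)+r$. Give the two ratio tests colour $25$; their spans are $[0,7]$ and $[8,22]$. Tests of the same colour have disjoint spans.

Place each test on the block of the other factor starting at
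$$t_0=b+8\kappa+3.$$
For tests of the first factor, let $b=n/4$ if $k\le n/2$, and $b=3n/4$ otherwise. For tests of the second factor, exchange these two values of $b$. Define $Q_n$ by intersecting $A\times A$ with all the cuts.

Every test exceeds $-7$ everywhere. With $K=7$, the second side of its box lies in $(t_0-\frac72,t_0+\frac92)$. Hence the boxes of one factor with the same $b$ are disjoint. Put $J_i=(in/4-1,\ in/4+208)$. In the $(s,t)$-plane, the four groups of boxes lie in
$$[0,\tfrac n2+4]\times J_1,\qquad[\tfrac n2,n]\times J_3,\qquad J_3\times[0,\tfrac n2+4],\qquad J_1\times[\tfrac n2,n].$$
These sets are disjoint for $n\ge1000$. So each witness is a vertex of $A\times A$ at which its own cut is tight and all other cuts are strict. By the check in Section 3, we have two strips and $Q_n$ carries all the tests. It has $2(n+1)+2(5n-6)=12n-10$ facets.

Let $Q'$ be any realization. By Lemma 4, all nodes are standard. The maps $\varphi_C,\varphi_D$ of (2) agree on $U_C\cap U_D=\langle1\rangle$, and their images meet in $\langle o\rangle$. They combine to an automorphism $\varphi$ of $V=U_C+U_D$ that matches every $R_s$ and $\tilde R_t$.

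Each facet inherited from $A\times A$ is spanned by two of these ridges, so it is matched. The other facets are matched by Lemma 5. Lemma 1 completes the proof. ∎

**Proof of Theorem A(2).** Call $(s,t)$ a *site* if $s,t$ are positive multiples of 3, at most $n/4-2$. There are at least $(n/13)^2$ sites. At any set of sites, add the inequalities
$$((X-s)^2)_C+((X-t)^2)_D\ge1.$$
They are strict at all witnesses. Each new facet is spanned by the four surviving vertices indexed by $(s\pm1,t)$ and $(s,t\pm1)$. These vertices are matched by (M1), so the resulting polytope is again projectively unique.

Fix $k$ and choose $kn$ sites. There are at least $n^{(k-o(1))n}$ choices, each giving at most $M=(k+12)n$ facets. The combinatorial type, together with the labels of the $2n+2$ product facets, determines the choice: a site is chosen exactly when $R_s\cap\tilde R_t=\emptyset$. Each type therefore occurs at most $M^{2n+2}$ times. This gives at least $n^{(k-2-o(1))n}$ types. Since $k$ is arbitrary, the claim follows. ∎

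## 5. Algebraic nodes

The next lemma is a von Staudt construction. As in [AP], order is used to distinguish a number from its conjugates.

**Lemma 6.** Let $\xi$ be an algebraic number in an open interval $I$. There are a finite set $S_\xi\subset I\cap\mathbb Q(\xi)$ containing $\xi$, and finitely many parallel and ratio tests, with the following properties.

- Their marked nodes lie in $S_\xi$ and their spans lie in $I$. The ratio tests have pairwise disjoint spans.
- In the setting of Lemma 4, suppose $S_\xi\subseteq S$ and $Q$ carries these tests, the ratio tests on a common block. If the rational elements of $S_\xi$ are standard, then all its elements are standard.

*Proof.* We may assume that $\xi$ is irrational and, after a rational translation, that $0\in I$. Put $\mathbb F=\mathbb Q(\xi)$.

*Construction.* Choose a $\mathbb Q$-basis of $\mathbb F$ consisting of numbers greater than 3. Let $\mathcal Y$ consist of its elements, their pairwise sums, and 4. For $y\in\mathcal Y$, put
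$$(u,v,w)=\lambda\,(y^2-2y-1,\ y^2+1,\ y^2+2y-1).$$
For $\lambda>0$ we have $0<u<v<w$ and $u^2+w^2=2v^2$. Thus
$$\alpha_y=6\,\frac{(X-r_y)^2-w^2}{w^2-u^2}$$
is a ratio test with marked nodes $r_y-u,\ r_y+u,\ r_y+v,\ r_y+w$. Choose rational $\lambda$ and $r_y$ so that the spans are disjoint and lie in $I$.

Choose rationals $a_0<a_1<a_2<\xi<a_3$ in $I$ such that $(a_2,a_3)$ contains no other conjugate of $\xi$. Let $S_0$ consist of these five numbers and the marked nodes.

Choose a $\mathbb Q$-basis $(e_k)$ of $\mathbb F$ in which all elements of $S_0$ have integer coefficients, say of absolute value at most $H$. For a large integer $M$, the set
$$S_1=\Big\{\sum_k c_ke_k/M:c_k\in\mathbb Z,\ |c_k|\le H\Big\}\cup\{js/M:s\in S_0,\ j=0,\dots,M\}$$
lies in $I$. Suppose $f:S_1\to\mathbb R$ satisfies $f(a+b)=f(a)+f(b)$ whenever $a,b,a+b\in S_1$. Then $f$ extends to a $\mathbb Q$-linear map $\mathbb F\to\mathbb R$, by induction on $\sum|c_k|$ and then on $j$.

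Choose a rational $\gamma>0$, smaller than all gaps in $S_1$, with $S_1+\gamma\subset I$. Put $S_\xi=S_1\cup(S_1+\gamma)$. Take a parallel test for every equality $a+b=a^*+b^*$ among four distinct elements of $S_\xi$.

*All points lie on the parabola.* Let $s\in S_1$ be irrational, and write $p=x_s$, $q=x_{s+\gamma}$. For every rational $a\in S_1$, the lines $p\,x_{a+\gamma}$ and $q\,x_a$ are parallel. Expanding the determinant gives
$$(q_1-p_1-\gamma)a^2+(p_2-q_2+2\gamma q_1-\gamma^2)a+(p_1-\gamma)q_2-(p_2-\gamma^2)q_1=0.$$
This holds for at least three values of $a$, so all coefficients vanish. It follows that $q_1=p_1+\gamma$, $p_2=p_1^2$ and $q_2=q_1^2$.

Thus $x_s=(f(s),f(s)^2)$ on $S_\xi$. Here $f$ fixes the rational elements, and $f(s+\gamma)=f(s)+\gamma$ for $s\in S_1$.

*The map $f$ is a field embedding.* Suppose $a,b,a+b\in S_1$ and $b\ne0$. The test for $(a+\gamma)+b=(a+b+\gamma)+0$ gives $f(a)+f(b)=f(a+b)$. So $f$ extends to a $\mathbb Q$-linear map on $\mathbb F$ with $f(1)=1$.

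The test $\alpha_4$ has rational marked nodes, so its ratio is 2. Hence every $\alpha_y$ has ratio 2. This says
$$0=f(u)^2+f(w)^2-2f(v)^2=8\lambda^2\big(f(y)^2-f(y^2)\big).$$
By polarization and the choice of $\mathcal Y$, the map $f$ is multiplicative.

*It is the identity.* By Lemma 2, the lines from $x_{a_0}$ to $x_{a_1},x_{a_2},x_\xi,x_{a_3}$ occur in this cyclic order in their pencil. Their slopes are $a_0+a_1$, $a_0+a_2$, $a_0+f(\xi)$ and $a_0+a_3$. Hence $a_2<f(\xi)<a_3$, and so $f(\xi)=\xi$. ∎

**Proof of Theorem A(3).** By part (1), we may assume $\mathbb F=\mathbb Q(\xi)$ with $\xi\in I=(0,1)$ irrational. Apply Lemma 6. Dilate its nodes and tests by a positive integer so that the rational nodes become integers. Let $\xi^*$ be the image of $\xi$.

Repeat the construction of $Q_n$ with these nodes added to both polygons. Use planarity tests for the resulting consecutive triples, and add the tests of Lemma 6. The new tests are independent of $n$ for large $n$. Give them additional blocks within bounded distance of $n/4$ for tests of the first factor, and of $3n/4$ for tests of the second. Use one block for the new ratio tests and a separate block for each other new test, spaced so that all boxes are disjoint.

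For large $n$, the proof of part (1) and Lemma 6 give a projectively unique polytope defined over $\mathbb F$. In a realization over $\mathbb K$, the spaces $L'_s$ are defined over $\mathbb K$. The four lines $L'_0\cap L'_s$, for $s=1,2,3,\xi^*$, have the same cross-ratio as these four numbers. Hence $\xi^*\in\mathbb K$. ∎

## 6. Making a given polytope projectively unique

A vertex of a $d$-polytope is *simple* if it lies in exactly $d$ facets.

**Theorem 7.** Let $P$ be an algebraic $d$-polytope, $d\ge4$. Let $\Gamma$ be a connected subgraph of its graph, with at least one edge. Suppose that all vertices of $\Gamma$ are simple and that every facet contains one of them. Let $O$ be a neighbourhood of the union of the facets containing an edge of $\Gamma$. Then there is a projectively unique $d$-polytope $Q$ with $Q\setminus O=P\setminus O$.

*Proof.* Call a facet *curved* if it contains an edge of $\Gamma$, and *fixed* otherwise. Write $\ell_i\ge0$ for the curved facets $F_i$, and $g\ge0$ for the fixed ones, all with algebraic coefficients.

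In each fixed facet, choose an *auxiliary edge* incident to a vertex of $\Gamma$. Below, $e$ is an edge of $\Gamma$ or an auxiliary edge, and $N(e)$ indexes the curved facets containing it.

- If $e\in\Gamma$, then $|N(e)|=d-1$. Put $A_e=\mathbb R^d$.
- If $e$ is auxiliary, then $|N(e)|=d-2$, and $N(e)\subset N(e_0)$ for some $e_0\in\Gamma$. Let $A_e$ be the hyperplane of its fixed facet.

Call distinct $i,j$ *partners* if they lie in a common $N(e)$. Then $F_i\cap F_j$ is a ridge.

**Step 1. Parabolic cylinders.** Choose rational affine functions $m_i$, and put $U_i=\langle1,m_i,\ell_i\rangle$. We require:

- **(a)** no $m_i$ is constant on an edge of $P$;
- **(b)** $\dim(U_i+U_j)=5$ for partners;
- **(c)** any $d-2$ of the spaces $U_i$, $i\in N(e)$, span $V$;
- **(d)** given a neighbourhood of the midpoint of $e$, for all small rational $\varepsilon>0$ it contains algebraic points that affinely span $A_e$ and satisfy $\ell_i=\varepsilon m_i^2$ for all $i\in N(e)$.

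Conditions (a)–(c) hold generically. Here we use $d\ge4$. In (c), the constant and the $\ell_i$ span a space of dimension $d-1$, and two of the $m_i$ complete it.

Condition (d) also holds generically. Number $N(e)$ as $1,\dots,r$, and take algebraic affine coordinates $(\tau,\ell_1,\dots,\ell_r)$ on $A_e$ centred at the midpoint. Near $(\tau,\varepsilon)=(0,0)$, the equations have an analytic solution $\ell_k(\tau,\varepsilon)$. Its Taylor coefficients are polynomials in the coefficients of the $m_i$.

Let $W(\tau,\varepsilon)$ be the Wronskian of $1,\tau,\ell_1,\dots,\ell_r$ with respect to $\tau$. The choice $m_1=\tau$, $m_k=\ell_{k-1}$ gives $\ell_k=\varepsilon^{2^k-1}\tau^{2^k}$, so $W\not\equiv0$. Hence $W\not\equiv0$ generically, and then $W(\cdot,\varepsilon)\not\equiv0$ for all small $\varepsilon>0$. So no arc of this curve lies in a hyperplane of $A_e$. Its points with rational $\tau$ are algebraic, being nonsingular solutions of equations with algebraic coefficients. This proves (d).

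We will use the charts $C_i=(m_i,\ell_i/\varepsilon)$. Put $f_i=\ell_i/\varepsilon-m_i^2$. If a quadratic $q$ has leading coefficient $c>0$ and real roots at distance at most 1, then
$$q_{C_i}=q(m_i)+cf_i\ge c\,(f_i-\tfrac14).\tag{3}$$

**Step 2. The choice of $\varepsilon$.** For partners $i,j$, the image of the relative interior of $F_i\cap F_j$ under $(m_i,m_j)$ is an open polygon. Inside it choose a compact rational polygon, and let $I_{ij},I_{ji}$ be its two coordinate projections. By (a), we can take it so large that $\operatorname{int}I_{ij}$ contains the value of $m_i$ at the midpoint of $e$ whenever $i,j\in N(e)$, and likewise for $I_{ji}$.

Let $\Omega_{ij}$ be an open neighbourhood of the compact polygon whose closure still lies in the open polygon. Let $\Omega_{ji}$ be its transpose. For small rational $\varepsilon>0$ we have:

- **(e)** Every $(s,t)\in\Omega_{ij}$ is the image of a point at which $f_i=f_j=0$, all other $f_k>1$, and all $g>0$.
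- **(f)** For each $e$ there is an algebraic affine basis $Z_e$ of $A_e$ on which $f_i=0$ for $i\in N(e)$, all other $f_k>1$, and all $g\ge0$. Moreover, $m_i(Z_e)\subset\operatorname{int}I_{ij}$ for distinct $i,j\in N(e)$.

For (e), lift $\overline{\Omega}_{ij}$ to a compact subset of the relative interior of the ridge, and move each point by $O(\varepsilon)$ using (b). Statement (f) follows from (d).

We will define $Q$ by the inequalities $g\ge0$, by chord inequalities with endpoints in the $I_{ij}$, and by cuts whose two summands satisfy (3). Each $i$ will have at least one chord inequality. It has the form
$$\ell_i\ge\varepsilon\big((a+b)m_i-ab\big),$$
with $a,b$ bounded independently of $\varepsilon$. Thus, as $\varepsilon\to0$, the set $Q$ lies in an arbitrarily small neighbourhood of $P$. Any point of $Q\setminus P$ has some $\ell_i<0$, so it is close to a curved facet. By (3), any point of $P\setminus Q$ has some $f_i\le1$, so it too is close to a curved facet.

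These estimates do not depend on the later choices. Fix $\varepsilon$ small enough that (e) and (f) hold, $Q$ is bounded, and $Q\setminus O=P\setminus O$.

**Step 3. Room for the tests.** Put
$$\Omega_{ij}^+=\{(s,t)\in\Omega_{ij}:t\in\operatorname{int}I_{ji},\ \sin(\omega(s-t))>0\}.$$
This set is disjoint from the transpose of $\Omega^+_{ji}$. Without the sine condition, every fibre over $s\in I_{ij}$ contains an interval whose length is bounded below, by compactness. So for large $\omega$, the first projection of $\Omega_{ij}^+$ covers $I_{ij}$.

Choose finitely many open rectangles $I\times J\subset\Omega^+_{ij}$ whose first sides cover $I_{ij}$. Choose $\eta\in(0,1)$ such that, for all partners, every interval of length at most $\eta$ meeting $I_{ij}$ lies in one of these first sides.

For every $z\in Z_e$ and distinct $i,j\in N(e)$, apply Lemma 6 to $m_i(z)$, using a subinterval of $I_{ij}$ of length less than $\eta$. Let $S_{ij}$ be the union of the resulting sets, and put $S_i=\bigcup_jS_{ij}$. Shrink the second side $J$ of each rectangle in $\Omega_{ij}^+$ so that it misses the finite set $S_j$.

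**Step 4. The polytope.** Let $n$ be a large common multiple of the denominators of the endpoints of the $I_{ij}$ and of the rational elements of the $S_i$. Put
$$T_i=S_i\cup\bigcup_j\big(I_{ij}\cap\tfrac1n\mathbb Z\big),\qquad T_{ij}=T_i\cap\operatorname{int}I_{ij}.$$
For each ordered pair $(i,j)$ of partners, take the following tests on the node set $T_{ij}$:

- three copies of each planarity test;
- the tests of Lemma 4 for the progression $\operatorname{int}I_{ij}\cap\frac1n\mathbb Z$;
- the tests of Lemma 6 belonging to $S_{ij}$;
- for each endpoint $a$ of $I_{ij}$, the *end test* $Y(Y-1)/2-6$ with marked nodes $Y=1,3,4$, where $Y=\pm n(X-a)$ increases into $I_{ij}$.

Tests required to share a block form a *batch*. Every other test is a batch by itself. Spans within a batch are disjoint, and their convex hull has length at most $\eta$ for large $n$.

There is an integer $K$, independent of $n$, such that no point lies in more than $K$ of these hulls and every test is at least $-K$ on $T_i$. Indeed, planarity tests are at least $-6$ on $T_i$, the grid and end tests have fixed minima, and the tests of Lemma 6 do not depend on $n$.

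Colour the hulls greedily from left to right with $K$ colours, so that hulls of one colour are disjoint. Assign each batch a rectangle $I\times J$ whose first side contains its hull. For each combination of rectangle and colour, choose a block in $J\cap\frac1n\mathbb Z$. Its nodes are consecutive in $T_j$, since $J$ misses $S_j$.

The intervals $\{\beta\le K\}$ have length $O(1/n)$, and their number is bounded. We may therefore make them pairwise disjoint, each inside its $J$. Place each batch on its block. All boxes for $(i,j)$ now lie in their rectangles and are pairwise disjoint. They are also disjoint from the transposed boxes for $(j,i)$.

Define $Q$ by the inequalities $g\ge0$, the chord inequalities of consecutive elements of each $T_i\cap I_{ij}$, and all the cuts.

**Step 5. The tests are carried.** For each witness choose a point as in (e). Call these points, and those of the $Z_e$, *control points*. At a control point, each $i$ satisfies either $f_i>1$, or $f_i=0$ and $m_i\in T_i$. By (3), all chord inequalities hold there. A chord of $C_i$ is tight only if $f_i=0$ and $m_i$ is one of its endpoints.

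Consider a cut $h=\alpha_{C_i}+\beta_{C_j}$ at a control point. Its first summand is at least $-K$, and its second is nonnegative.

- If $f_i>1$, the first summand is positive, so $h>0$.
- If $f_j>1$, the second summand exceeds $3n^2/8$, which exceeds $K$ for large $n$. Again $h>0$.
- If $f_i=f_j=0$, then $h>0$ unless $(m_i,m_j)$ lies in the box of $h$. Points of $Z_e$ do not, because there $m_j\in S_j$. Witness points of other tests do not, because the boxes are disjoint.

So all control points lie in $Q$, and exactly the five required inequalities are tight at each witness point. By the check in Section 3, $(C_i,T_{ij})$ and $(C_j,T_{ji})$ are strips, and all tests are carried. Write $R_{i,s}$ and $L_{i,s}$ for the ridges and spaces of $C_i$.

Each $z\in Z_e$ lies on the ridges $R_{i,m_i(z)}$ for $i\in N(e)$. By (c), it is a vertex of $Q$, with
$$z^\perp=\sum_{i\in N(e)}L_{i,m_i(z)}.\tag{4}$$

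**Step 6. One linear map.** Let $Q'$ be any realization. Lemmas 2–4 and 6 give nonzero functions $o_{ij}=o_{ji}$ and injective linear maps $\varphi_{ij}:U_i\to V$ with
$$\varphi_{ij}(1)=o_{ij},\qquad\varphi_{ij}(L_{i,s})=L'_{i,s}\quad\text{for }s\in S_{ij}\cup\big(T_{ij}\cap\tfrac1n\mathbb Z\big).$$

Let $i,j,k\in N(e)$ be distinct. The interiors of $I_{ij}$ and $I_{ik}$ overlap, so for large $n$ they share four grid points. The corresponding $L_{i,s}$ are four lines of $\mathbb P(U_i)$, no three concurrent. Hence $\varphi_{ij}$ and $\varphi_{ik}$ are proportional. In particular, all $o_{ij}$ with $i,j\in N(e)$ are proportional.

Adjacent edges of $\Gamma$ share $d-2\ge2$ curved facets. Since $\Gamma$ is connected, all $o_{ij}$ are proportional. Rescale the maps so that they all send $1$ to the same function $o$. Then, for fixed $e$ and $i\in N(e)$, the map $\varphi_{ij}$ is independent of $j\in N(e)\setminus\{i\}$.

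Fix $e\in\Gamma$, distinct $i,j\in N(e)$, and $z\in Z_e$. For $u\in U_i$ we have $u-u(z)\in L_{i,m_i(z)}$. Therefore
$$(\varphi_{ij}u)(z')=u(z)\,o(z').$$
Here $o(z')\ne0$, since otherwise $z'$ would lie on several disjoint ridges $R'_{i,s}$. Define $\psi,\psi':V\to\mathbb R^{Z_e}$ by
$$\psi(u)=(u(z))_z,\qquad\psi'(u)=\big(u(z')/o(z')\big)_z.$$
Then $\psi$ is an isomorphism, and $\psi'\varphi_{ij}=\psi|_{U_i}$. By (c), $\psi'$ is surjective, hence an isomorphism. Thus $\varphi_e=\psi'^{-1}\psi$ extends every $\varphi_{ij}$ with $i,j\in N(e)$.

For adjacent edges $e,e^*$ of $\Gamma$, the maps $\varphi_e$ and $\varphi_{e^*}$ agree on $U_i$ for all $i\in N(e)\cap N(e^*)$. They are equal by (c). So one $\varphi\in GL(V)$ extends all the $\varphi_{ij}$.

**Step 7. All facets are matched.** Every $s\in T_{ij}$ is a grid point or lies in some $S_{ik}$. So $\varphi$ matches all ridges of all strips. It therefore matches:

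- the cuts, by Lemma 5;
- the chord facets between two nodes of a strip, by (M2);
- the vertices in every $Z_e$, by (4) and (M1);
- the fixed facets, which are spanned by the sets $Z_e$ of auxiliary edges.

There remains the chord facet $F$ from an endpoint of $I_{ij}$ to the adjacent node $s$. For large $n$, this is the node $Y=1$ of the end test. The cut of that test is
$$h=\big(Y(Y-1)/2\big)_{C_i}+(\beta-6)_{C_j}.$$
The first summand defines $F$, and the second vanishes on $R_{j,t_4}$.

Start at the witness point of $(s,t_4)$ and move slightly along this chord, keeping $m_j,\ell_j$ fixed. We stay in $Q$ and in $\{h=0\}$. So the face $G=R_{j,t_4}\cap\{h=0\}$ has codimension 3, lies in $F$, and is not contained in $R_{i,s}$. It is matched by (M1). Together with $R_{i,s}$ it spans $F$, which is matched by (M2).

Lemma 1 now shows that $Q$ is projectively unique. ∎

## 7. Density and prescribed facets

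**Proof of Theorem B.** Approximate the convex body by a simple rational polytope $P$. Apply Theorem 7 with $\Gamma$ the whole graph and $O$ a small neighbourhood of $\partial P$. This proves density. Polytopes with a bounded number of vertices cannot approximate a ball, so infinitely many types occur. ∎

**Proof of Theorem C.** Let $F$ be an algebraic $(d-1)$-polytope, and form a pyramid over it with algebraic apex $a$. For every nonempty proper face $\sigma$ of $F$, in order of decreasing dimension, stellarly subdivide the face $\operatorname{conv}(\{a\}\cup\sigma)$. Each subdivision is realized by adding an algebraic point $p_\sigma$ just beyond that face [ES].

The resulting polytope still has $F$ as a facet. Its facets containing $a$ are the simplices
$$\operatorname{conv}\{a,p_{\sigma_0},\dots,p_{\sigma_{d-2}}\},$$
one for each complete flag $\sigma_0\subset\dots\subset\sigma_{d-2}$ of $F$. Across the ridge opposite $a$ lies the simplex $\operatorname{conv}\{\sigma_0,p_{\sigma_0},\dots,p_{\sigma_{d-2}}\}$. Every vertex belongs to one of these simplices.

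Let $P$ be the polar polytope with respect to a rational interior point, and let $w$ be its vertex dual to $F$. Let $\Gamma$ consist of all edges with an endpoint in the facet dual to $a$. By the description above, $\Gamma$ is connected, its vertices are simple, and it meets every facet.

A facet containing an edge of $\Gamma$ is dual to $a$ or to some $p_\sigma$, so it misses $w$. Theorem 7 therefore gives a projectively unique $Q$ that agrees with $P$ near $w$ and near the centre of polarity. The polar of $Q$ has $F$ as a facet. It is projectively unique, since isomorphic cones have isomorphic duals. ∎

**Proof of Corollary D.** In their proof of the five-dimensional case, Adiprasito and Padrol [AP] show the following. If a 3-polytope $F$ is sufficiently close to the unit ball, then no projective copy of $F$ is a face of a subpolytope of a connected sum of polytopes with at most six facets each. Stacked 4-polytopes are such connected sums.

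Choose such an $F$ with rational vertices and apply Theorem C. Every realization of the resulting 4-polytope has a projective copy of $F$ as a facet. ∎
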